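\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{quest}[thm]{Question}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
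\newcommand{\GA}{\operatorname{GA}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dis}{\mathrm{dis}}

\title[Holonomy groups of Lie foliations]{Holonomy groups of Lie foliations\\ on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected Lie group with the Lie algebra of a real linear algebraic group; for instance, any semisimple one. It is shown that every finitely generated subgroup of $G$ is contained in the holonomy group of a Lie $G$-foliation with dense leaves on a closed manifold. Hence these foliations need be neither arithmetic nor rigid, even when $G$ is simple of higher rank. The construction also disproves, for every non-compact simple $G$, a conjecture of \'Alvarez L\'opez and Kordyukov on the distributional traces of a Lie foliation. Some hypothesis on $G$ is needed: we exhibit a three-dimensional group that is not the structural group of any Lie foliation on a closed manifold.
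\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\FF$ be a Lie foliation on a closed connected manifold $M$, with simply connected structural group $G$. Its transverse dynamics is given by a finitely generated subgroup $\Gamma\subset G$, the {\em holonomy group}, acting by left translations. Every Riemannian foliation on a closed manifold is assembled from foliations of this kind \cite{Molino}. \'Alvarez L\'opez and Kordyukov attached to $\FF$ a Lefschetz distribution on $G$ \cite{AK:Lie}, and they developed transversality and $\Lambda$-Lefschetz numbers for foliation maps with a view to computing it \cite{AK:transv}. Their trace formula is of Selberg's type, with $\Gamma$ in the place of a lattice. Its scope depends on the {\em realization problem}, which goes back to Haefliger \cite{Haefliger,Ghys}: which groups $G$ and $\Gamma$ occur?

The classical examples are homogeneous. They come from a cocompact lattice in a Lie group that maps onto $G$. If $G$ is simple and non-compact and the leaves are dense, then their holonomy groups are arithmetic by Margulis' theorem. Arithmeticity still holds if the leaves are only assumed to be suitable locally symmetric spaces, as proved by Zimmer \cite{Zimmer} and by Meigniez and Nozawa \cite{MN}. As far as we know, in all previous examples with such a group $G$ and dense leaves, $\Ad(\Gamma)$ is defined over a number field.

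In this paper, we show that there is no restriction of this type in general. Let $R$ be the radical of $G$ and $N$ its nilradical, so that $R/N$ is a vector space. We call $G$ {\em admissible} if $R/N$ is spanned by the classes of the elements $r\in R$ such that all eigenvalues of $\Ad(r)$ are algebraic units. Semisimple groups are admissible, and so is any $G$ with the Lie algebra of a real linear algebraic group. The main result (Theorem~\ref{t:main}) is the following.
\begin{quote}
\em If $G$ is admissible, then every finitely generated subgroup of $G$ is contained in the holonomy group of a Lie $G$-foliation with dense leaves on a closed manifold.
\end{quote}
Consequently, for every semisimple $G$, there are closed manifolds on which Lie $G$-foliations with dense leaves have arbitrarily many moduli (Theorem~\ref{t:moduli}). The method also realizes specific groups exactly. For instance, the inverse image of $\SL_3(\Z[\sqrt2,\pi])$ in the universal covering of $\SL_3(\R)$ is a holonomy group (Example~\ref{ex:SL3}).

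The proof uses connected sums of foliations along closed submanifolds transverse to the leaves. Such a submanifold carries a Lie $G$-foliation itself, and the difficulty is to find submanifolds that are shared by a rigid foliation and a flexible one. We find them in the cusps of {\em non-cocompact} arithmetic quotients. These quotients can be truncated transversely to the leaves. The cusps have solvable holonomy groups, to which arbitrary unipotent elements of a minimal parabolic subgroup can be added, and unipotent elements generate any non-compact simple group.

The same submanifolds affect the trace formula. The Lefschetz distribution is the alternating sum of distributional traces $\Tr^i_\dis(\FF)$. Conjecture~1.7 of \cite{AK:Lie} states that, if the leaves are dense and the codimension is positive, then
\begin{equation}\label{e:conj}
\Tr^i_\dis(\FF)-\beta^i_\Lambda(\FF)\,\delta_e
\end{equation}
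is $C^\infty$ around the identity element $e$, where $\beta^i_\Lambda(\FF)$ is Connes' $\Lambda$-Betti number. We prove that this fails in degree one for every non-compact semisimple $G$ (Theorem~\ref{t:traces}). Our examples do not bear on the weaker expectation that $\beta^i_\Lambda(\FF)>0$ forces the reduced leafwise cohomology of degree $i$ to have infinite dimension.

Finally, admissibility cannot be omitted. Let $G_\lambda=\R^n\rtimes\R$, where $\R$ acts diagonally with non-zero real weights $\lambda_1,\dots,\lambda_n$. We prove that $G_{(1,\sqrt2)}$ is not the structural group of any Lie foliation on a closed manifold. Moreover, unless the $\Q$-linear span of the weights has dimension two, $G_\lambda$ occurs if and only if it is admissible (Theorem~\ref{t:obstruction}). This leaves the following problem open.

\begin{quest}
Is the structural group of every Lie foliation on a closed manifold admissible?
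\end{quest}

Some cases of the main result were known. For compact $G$, it follows from the suspension construction, and for nilpotent $G$ it is due to Haefliger \cite{Haefliger}. For solvable $G$, it is essentially due to Meigniez \cite{Meigniez1,Meigniez2}, who constructed non-homogeneous and deformable Lie foliations from groups containing a uniform polycyclic subgroup. The idea of enlarging a holonomy group by surgery is taken from his work, and from the non-homogeneous $\mathfrak{sl}_2(\R)$-foliation of Hector, Matsumoto and Meigniez \cite{HMM}, which has an $S$-arithmetic origin. The new case is the one where $G$ has a non-compact simple factor. The function used for the truncation follows ideas of Kazhdan and Margulis \cite{KM} and of Gelander \cite{Gelander}; we only differentiate it along the leaves.

In the direction of rigidity, infinitesimally rigid Lie foliations with dense leaves are constructed in \cite{GZ}. The realization of Lie algebras by flows of codimension three is studied in \cite{GR,HLR}. Algebraicity statements related to Theorem~\ref{t:obstruction} are proved in \cite{Nozawa} when the holonomy group is polycyclic.

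\section{Preliminaries}\label{s:prelim}

All manifolds and maps are $C^\infty$, and structural groups are connected and simply connected. Let $\fg$ be the Lie algebra of $G$. A {\em Lie $G$-foliation} $\FF$ on a manifold $M$ is given by a $\fg$-valued $1$-form $\omega$, surjective at every point, such that $d\omega+\frac12[\omega,\omega]=0$; then $T\FF=\ker\omega$. Suppose that $M$ is connected, with universal covering $\widetilde M$. The lift of $\omega$ is the pull-back of the Maurer--Cartan form by a submersion $D:\widetilde M\to G$. This {\em developing map} is unique up to left translations, and
$$
D\circ\sigma=h(\sigma)\,D\;,\qquad\sigma\in\pi_1M\;,
$$
for a homomorphism $h:\pi_1M\to G$, whose image is the holonomy group. Conversely, any submersion with this equivariance defines a Lie $G$-foliation. If $M$ is closed, then $D$ is a fiber bundle with connected fibers, and the leaves are dense just when the holonomy group is dense \cite{Fedida,Molino}.

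A homotopy of maps into $M$ is {\em integrable} if every point moves inside a leaf. Since $D$ is constant on the lifted leaves, integrably homotopic maps pull $\omega$ back to the same form.

Let $M$ be closed. For $Y\in\fg$, the flow of any vector field $Y'$ with $\omega(Y')=Y$ has a lift that covers the right translations by $\exp(tY)$. By composing such flows, we get a diffeomorphism $\phi_g$ for each $g\in G$. It is isotopic to the identity, and the corresponding lift satisfies
\begin{equation}\label{e:phi g}
D\circ\tilde\phi_g=D\cdot g\;.
\end{equation}
These maps represent the {\em structural transverse action} of \cite{AK:Lie}.

A {\em marked $G$-foliation} is a pair $X=(M,D)$ formed by a closed connected manifold and a developing map of a Lie $G$-foliation on it. Its holonomy group is denoted by $\Gamma(X)$. For $g\in G$, let $gX=(M,gD)$, so that $\Gamma(gX)=g\Gamma(X)g^{-1}$. Given $X'=(M',D')$, we write
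$$
X\to X'
$$
if there is a map $f:M\to M'$ with a lift $\tilde f$ such that $D'\circ\tilde f=D$. Then $f^*\omega'=\omega$, the map $f$ is transverse to the leaves, and $\Gamma(X)\subset\Gamma(X')$. Covering transformations give $\gamma X\to X$ for all $\gamma\in\Gamma(X)$.

Let $\sim$ be the equivalence relation generated by these arrows. It is invariant by $G$, and therefore
$$
G_X=\{g\in G\mid gX\sim X\}
$$
is a subgroup that only depends on the class of $X$. It contains $\Gamma(X')$ whenever $X'\sim X$.

\section{Connected sums along transverse submanifolds}\label{s:sums}

\begin{prop}\label{p:sum}
Let $X_0$, $X_1$ and $X_2$ be marked $G$-foliations, and let $g\in G$.
\begin{enumerate}
\item If $X_0\to X_1$ and $X_0\to X_2$, then there is some $X$ with $X_1\to X$, $X_2\to X$ and $\Gamma(X)=\langle\Gamma(X_1),\Gamma(X_2)\rangle$.
\item If $X_0\to X_1$ and $gX_0\to X_1$, then there is some $X$ with $X_1\to X$ and $\Gamma(X)=\langle\Gamma(X_1),g\rangle$.
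\end{enumerate}
\end{prop}

\begin{proof}
Write $X_i=(M_i,D_i)$. Let $V=M_1\sqcup M_2$ in case~(1), and $V=M_1$ in case~(2). The two arrows are given by maps $f_1,f_2:M_0\to V$. Embed $V$ in a Euclidean space with normal bundle $\nu$, and take an embedding $\iota:M_0\to S^{k-1}$ with $k$ large. Let $\pi:E\to V$ be the unit sphere bundle of
$$
\nu\oplus\R^k\oplus\R^k\oplus\R\;.
$$
The components of $E$ have the same dimension, and $TE\oplus\R$ is trivial. Endow $E$ with the pull-back Lie foliation, whose form is denoted by $\omega_E$. The last summand defines a section $j:V\to E$. For $i=1,2$, let $e_i(x)$ be the point over $f_i(x)$ given by $\iota(x)$ in the $i$th copy of $\R^k$. Then $e_1$, $e_2$ and $j$ are embeddings with disjoint images, and $e_i^*\omega_E=\omega_0$.

Since $e_i$ is transverse to the leaves, its normal bundle $\nu_i$ can be realized by vectors tangent to the leaves. The bundles $\nu_i\oplus TM_0\oplus\R$ are trivial, and $\nu_1$ and $\nu_2$ have the same rank, which we can take greater than $\dim M_0+2$. So they are isomorphic, and we identify them as Euclidean bundles. After rescaling, the exponential map of the leaves gives tubular embeddings $\tau_i$ of the bundle of disks of radius $2$, with images disjoint from each other and from $j(V)$. Each disk is mapped into a leaf. Hence $\tau_i^*\omega_E$ is the pull-back of $\omega_0$.

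Let $E^\circ=E\setminus(e_1(M_0)\cup e_2(M_0))$, and define $M$ by making in $E^\circ$ the identifications
\begin{equation}\label{e:neck}
\tau_1(\rho v)=\tau_2((1-\rho)v)\;,\qquad|v|=1\;,\quad0<\rho<1\;.
\end{equation}
This is a closed connected manifold, and $\omega_E$ induces a Lie $G$-foliation on it. Regard $j$ as a map to $M$. Choose the developing map $D$ so that $D\circ\tilde j=D_1$ on $\widetilde M_1$, and let $X=(M,D)$. Then $X_1\to X$.

Fix $x\in M_0$, a lift $\tilde x$, and a unit normal vector $v$ at $x$. The points $jf_i(x)$ and $\tau_i(v/2)$ lie in the same leaf of $E$. The removed submanifolds have codimension at least three in every leaf, so these points also lie in the same leaf of $E^\circ$. Joining two such paths, we get a path $c$ in a leaf of $M$, from $jf_1(x)$ to $jf_2(x)$. Moreover $j:V\to E^\circ$ induces isomorphisms of the fundamental groups of the components.

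In case~(1), lift $j|_{M_2}$ so that a lift of $c$ joins $\tilde j\tilde f_1(\tilde x)$ to $\tilde j\tilde f_2(\tilde x)$. The developing maps $D\circ\tilde j$ and $D_2$ both take the value $D_0(\tilde x)$ at $\tilde f_2(\tilde x)$, and so they are equal. Thus $X_2\to X$, and $\Gamma(X)$ is as stated by van Kampen's theorem.

In case~(2), let $c'$ be the projection to $M_1$ of a path from $\tilde f_2(\tilde x)$ to $\tilde f_1(\tilde x)$. Along this path, $D_1$ goes from $gD_0(\tilde x)$ to $D_0(\tilde x)$, whereas $D$ is constant along the lifts of $c$. So the loop $c\cdot j(c')$ has holonomy $g^{-1}$. By van Kampen's theorem, this loop and $j_*\pi_1M_1$ generate $\pi_1M$.
\end{proof}

\begin{cor}\label{c:sum}
Every finite subset of $G_X$ is contained in $\Gamma(X')$ for some $X'$ with $X\to X'$.
\end{cor}

\begin{proof}
By Proposition~\ref{p:sum}-(1), having arrows to a common target is a transitive relation, and thus it equals $\sim$. If $X\to X_1$ and $g\in G_X=G_{X_1}$, we get $X_1\to X_2$ and $gX_1\to X_2$ for some $X_2$. By Proposition~\ref{p:sum}-(2), there is an arrow $X_2\to X_3$ with $g\in\Gamma(X_3)$. The result follows by induction.
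\end{proof}

So our goal is to find some $X$ with $G_X=G$.

\section{Nilpotent extensions}\label{s:nil}

Let $N$ be a simply connected nilpotent Lie group, with Lie algebra $\fn$. A subgroup $\Sigma\subset N$ will be called {\em full} if it is finitely generated and its image spans $N/[N,N]$. Then $\Sigma$ is a cocompact lattice in its Malcev completion $\widehat\Sigma$, and any homomorphism from $\Sigma$ to a simply connected nilpotent Lie group extends uniquely to $\widehat\Sigma$ \cite[Chapter~II]{Raghunathan}. In particular, the inclusion extends to a surjective homomorphism $p:\widehat\Sigma\to N$.

Suppose that $G=N\rtimes L$. Let $X=(M,D)$ be a marked $L$-foliation, and let $\Sigma\subset N$ be a full subgroup normalized by $\Gamma(X)$. Then $\pi_1M$ acts on $\Sigma$ and on $\widehat\Sigma$. The action
$$
(s,\sigma)\cdot(y,x)=(s\,\sigma(y),\sigma x)
$$
of $\Sigma\rtimes\pi_1M$ on $\widehat\Sigma\times\widetilde M$ is free, properly discontinuous and cocompact. The submersion $(y,x)\mapsto p(y)D(x)$ is equivariant. So it defines a marked $G$-foliation $X[\Sigma]$, with holonomy group $\Sigma\,\Gamma(X)$. By the functoriality of the Malcev completion,
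\begin{gather}
X[\Sigma]\to X'[\Sigma']\qquad\text{if $X\to X'$ and $\Sigma\subset\Sigma'$}\;,\label{e:functor}\\
g(X[\Sigma])\to(gX)[g\Sigma g^{-1}]\qquad\text{if $g\in L$}\;.\label{e:conjugate}
\end{gather}

Given a finite-dimensional representation of $L$, an element of $L$ will be called {\em integral} if its eigenvalues are algebraic units. A marked $L$-foliation is {\em integral} if all elements of its holonomy group are. Let $\approx$ be the equivalence relation generated by the arrows between integral marked foliations; it is invariant by $L$. In this section, the representation is $\fn$.

\begin{lem}\label{l:full}
If $X$ is integral, then every finite subset of $N$ is contained in a full subgroup normalized by $\Gamma(X)$.
\end{lem}

\begin{proof}
By a theorem of Shirshov \cite[Section~4.2]{Rowen}, a ring generated by finitely many matrices is a finitely generated $\Z$-module if all products of the generators are integral over $\Z$. This applies to the ring of endomorphisms of $\fn$ generated by $\Gamma(X)$. Hence there is a finitely generated $\Gamma(X)$-invariant additive subgroup $I\subset\fn$ containing a basis of $\fn$ and the logarithms of the given elements. Let $\Sigma$ be the group generated by $\exp I$. It only remains to check that $\Sigma$ is finitely generated.

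Take the free nilpotent real Lie algebra on a $\Z$-basis of $I$, of the same class as $\fn$. The exponentials of the integral combinations of its generators lie in a lattice of the corresponding group \cite[Theorem~2.12]{Raghunathan}. The image of this lattice in $N$ is a finitely generated nilpotent group containing $\Sigma$. So $\Sigma$ is finitely generated.
\end{proof}

\begin{prop}\label{p:extension}
Suppose that $X$ is integral, and that $gX\approx X$ for all $g\in L$. Then $G_{X[\Sigma]}=G$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:full} and~\eqref{e:functor}, the class of $X[\Sigma]$ for $\sim$ is independent of $\Sigma$, and only depends on the class of $X$ for $\approx$. So $L\subset G_{X[\Sigma]}$ by~\eqref{e:conjugate}. Any element of $N$ belongs to the holonomy group of some $X[\Sigma']$, and thus to $G_{X[\Sigma]}$.
\end{proof}

\section{Truncation of arithmetic quotients}\label{s:arith}

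Let $S$ be a non-trivial simply connected semisimple Lie group, with Lie algebra $\fs$ and center $Z$. Let $S=UAK$ be an Iwasawa decomposition. Thus $U$ is nilpotent, $A$ is abelian, $Z\subset K$, and $K/Z$ is compact. Take a basis $Y_1,\dots,Y_r$ of the Lie algebra of $A$ on which the restricted roots have integral values. Complete it to a basis $\BB$ of $\fs$ formed by common eigenvectors of the operators $\ad Y_i$.

We can assume that the structure constants of $\BB$ are algebraic. Indeed, $\fs$ has a rational form \cite{Borel}. Once the integral eigenvalues are fixed, the conditions on $\BB$ are polynomial equations and an inequation over $\Q$. They have a real solution, and so a real algebraic one by Tarski's principle. The new vectors $Y_i$ span an $\R$-diagonalizable abelian subalgebra of maximal dimension, which again belongs to an Iwasawa decomposition. After multiplying $\BB$ by a positive integer, the structure constants lie in the ring of integers $O$ of a number field $F\subset\R$, and we can suppose that $\sqrt2\in F$.

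Let $\LL$ be the $O$-span of $\BB$. It is a Lie ring, and a lattice in the semisimple Lie algebra $\hat\fs=\LL\otimes_\Z\R$. The inclusion $F\subset\R$ and the other archimedean places of $F$ give a decomposition into ideals,
$$
\hat\fs=\fs\oplus\fh\;.
$$
Both projections are injective on $\LL\otimes\Q$, because $F\ne\Q$. Let $\widehat S=\Ad(S)\times H$ be the identity component of $\Aut(\hat\fs)$, and let $\Delta$ be any subgroup of finite index in the stabilizer of $\LL$ in $\widehat S$. The projection of $\Delta$ to $\Ad(S)$ has an inverse image $\Delta_S\subset S$, whose elements are integral for the adjoint representation.

The $\fs$-component of the Maurer--Cartan form defines a Lie $S$-foliation on $W=\Delta\backslash\widehat S$. Its leaves are the orbits of $H$.

\begin{lem}\label{l:exhaustion}
There is a proper function $\psi:W\to[0,\infty)$ whose derivative along the leaves is non-zero wherever $\psi>0$.
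\end{lem}

\begin{proof}
A Cartan involution gives an inner product on $\hat\fs$ with three properties: $\fs$ is orthogonal to $\fh$, the space $\ad\fh$ is stable under transposition, and $|x|$ is the Hilbert--Schmidt norm of $\ad x$. Let $n=\dim\hat\fs$. Take a function $\varphi$ on $(0,\infty)$ that tends to $\infty$ at $0$, has negative derivative on $(0,1/n)$, and vanishes on $[1/n,\infty)$. Define $\psi$ by the locally finite sum
$$
\psi(\Delta g)=\sum_{0\ne x\in g^{-1}\LL}\varphi(|x|^2)\;.
$$

Suppose that $\psi(\Delta g)>0$. Let $x_1,\dots,x_m$ be the non-zero vectors of $g^{-1}\LL$ with $|x_i|^2<1/n$. Any non-empty product of the operators $\ad x_i$ preserves the lattice $g^{-1}\LL$. So its trace is an integer. This trace has absolute value less than one, and hence it vanishes. It follows that these products span an algebra of nilpotent operators. Therefore the operators $a_i=\ad x_i|_\fh$ are strictly upper triangular in some orthonormal basis of $\fh$. They are non-zero, because $\LL$ projects injectively to $\fh$. Let
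$$
b=\sum_ic_i\,[a_i,a_i^T]\in\ad\fh\;,\qquad c_i=-\varphi'(|x_i|^2)>0\;.
$$
For a diagonal matrix $d$ with strictly decreasing entries $d_j$, we have
$$
\Tr(db)=\sum_ic_i\sum_{j<l}(d_j-d_l)\,(a_i)_{jl}^2>0\;.
$$
So the symmetric operator $b$ is non-zero. For $y\in\fh$,
$$
\frac{d}{dt}\Big|_{t=0}\psi(\Delta g\,e^{t\ad y})
=2\sum_ic_i\Tr\big([\ad y,a_i]\,a_i^T\big)=2\Tr(\ad y\cdot b)\;,
$$
which is positive when $\ad y=b$.

To prove properness, suppose that $\psi(\Delta g_i)$ is bounded. The lattices $g_i^{-1}\LL$ have the same covolume, and their non-zero vectors stay away from zero. By Mahler's criterion, after passing to a subsequence, they have bases that converge to a basis of $\hat\fs$. Let $\LL'$ be the lattice spanned by the limit. The structure constants of these bases are integers, and so they are eventually constant. Hence, for $i$ large, $g_i^{-1}\LL=\alpha_i\LL'$ for automorphisms $\alpha_i\to\id$, which eventually belong to $\widehat S$. Since $g_i\alpha_i\LL'=\LL$, there are only finitely many cosets $\Delta g_i\alpha_i$. So $\Delta g_i$ has a convergent subsequence.
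\end{proof}

For $c>0$, let
$$
W_c=\{(w,s)\in W\times\R\mid\psi(w)+s^2=c\}\;.
$$
By Lemma~\ref{l:exhaustion}, this is a closed manifold, transverse to the pull-back foliation of $W\times\R$. So it carries a Lie $S$-foliation. The projection $W_c\to W$ has the section
\begin{equation}\label{e:section}
w\mapsto\big(w,\sqrt{c-\psi(w)}\big)
\end{equation}
over the set $\{\psi<c\}$, which contains any given compact set when $c$ is large.

Next, we construct a marked foliation with solvable holonomy group that maps to $W$. Let $\epsilon$ be a positive power of $3+2\sqrt2$. This unit is totally positive, so it has a logarithm $\ell\in\Q(\sqrt2)\otimes\R\subset F\otimes\R$. Define a homomorphism $A\to\widehat S$, $a\mapsto\hat a$, by
$$
\exp(t\log\epsilon\cdot Y_i)\mapsto e^{t\ad(\ell Y_i)}\;.
$$
The first component of $\hat a$ is $\Ad(a)$. Let $A_0\subset A$ be the lattice generated by the elements $\exp(\log\epsilon\cdot Y_i)$. For $a\in A_0$, the map $\hat a$ multiplies each vector of $\BB$ by a power of $\epsilon$, and so it preserves $\LL$. Replacing $\epsilon$ by a power, we get $\hat a\in\Delta$ for all $a\in A_0$.

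Let $\LL_+$ be the $O$-span of the positive root vectors in $\BB$, and let $\widehat U\subset\widehat S$ be the unipotent group with Lie algebra $\LL_+\otimes\R$. If $x\in\LL$ and $\ad x$ is nilpotent, then
\begin{equation}\label{e:unipotent}
e^{m\ad x}\in\Delta\quad\text{for some integer $m>0$}\;.
\end{equation}
So the discrete group $\Delta\cap\widehat U$ lies in no proper connected subgroup of $\widehat U$, and therefore it is cocompact. The logarithms of its elements belong to $\LL\otimes\Q$. Hence it projects isomorphically onto a full subgroup $U_0\subset U$, which is normalized by $A_0$ and has Malcev completion $\widehat U$.

The torus $A_0\backslash A$ and the identity map of $A$ form a marked $A$-foliation $T$. Then $T[U_0]$ is a marked $UA$-foliation. Any marked $UA$-foliation $X=(M,D)$ induces a marked $S$-foliation $X^S$ on $M\times K/Z$, with developing map
$$
\widetilde M\times K\to S\;,\qquad(x,\kappa)\mapsto D(x)\kappa\;,
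$$
and holonomy group $\Gamma(X)Z$. This operation preserves arrows and commutes with the action of $UA$. Let
$$
X_S=T[U_0]^S\;.
$$

\begin{prop}\label{p:arith}
For any finite subset of $\Delta_S$, there is an arrow $X_S\to X'$ such that $\Gamma(X')$ contains this subset and is contained in $\Delta_S$.
\end{prop}

\begin{proof}
The map
$$
\widehat U\times A\times K\to\widehat S\;,\qquad(u,a,\kappa)\mapsto u\,\hat a\cdot(\Ad(\kappa),1)\;,
$$
descends to a map from the manifold of $X_S$ to $W$. Its first component is the composite of the developing map of $X_S$ with $\Ad$, so it preserves the forms $\omega$. For $c$ large, composition with~\eqref{e:section} gives an arrow from $X_S$ to a suitably marked component $X'$ of $W_c$.

The composite of the holonomy homomorphism of $X'$ with $\Ad$ factors through $\pi_1W\to\Delta\to\Ad(S)$. So $\Gamma(X')\subset\Delta_S$. Finitely many given elements of $\Delta$ are represented by loops in $W$, which lift by~\eqref{e:section} when $c$ is large. The result follows because $Z\subset\Gamma(X_S)$.
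\end{proof}

\section{Realization of finitely generated subgroups}\label{s:main}

\begin{thm}\label{t:main}
Let $G$ be admissible. Then every finitely generated subgroup of $G$ is contained in the holonomy group of a Lie $G$-foliation with dense leaves on a closed connected manifold. In particular, this holds if $\fg$ is the Lie algebra of a real linear algebraic group.
\end{thm}

The main step is the semisimple case, where we keep the notation of Section~\ref{s:arith} and use the adjoint representation to define integrality.

\begin{prop}\label{p:semisimple}
$X_S$ is integral, and $gX_S\approx X_S$ for all $g\in S$.
\end{prop}

\begin{proof}
The eigenvalues of the elements of $UA_0Z$ are powers of $\epsilon$. So $X_S$ is integral, and Lemma~\ref{l:full} applies to $T$ and $U$. Let $S'$ be the subgroup of elements $g\in S$ with $gX_S\approx X_S$.

Given $u\in U$ and $a\in A$, take a full subgroup $\Sigma\subset U$ normalized by $A_0$ and containing $u$, $U_0$ and $aU_0a^{-1}$. A translation of the torus gives $aT\to T$. By~\eqref{e:functor} and~\eqref{e:conjugate}, we have $T[U_0]\to T[\Sigma]$ and
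\begin{gather*}
u(T[U_0])\to u(T[\Sigma])\to T[\Sigma]\;,\\
a(T[U_0])\to(aT)[aU_0a^{-1}]\to T[\Sigma]\;.
\end{gather*}
All the holonomy groups involved are contained in $UA_0$. Inducing to $S$, we obtain $UA\subset S'$.

By Proposition~\ref{p:arith}, we also have $\Delta_S\subset S'$. Thus, by~\eqref{e:unipotent}, for each negative root vector $x\in\BB$, the group $S'$ contains $\exp(mx)$ for some $m>0$. Conjugating by $A$ and taking inverses, we get $\exp(\R x)\subset S'$. These one-parameter groups and $U$ generate the product of the non-compact simple factors of $S$.

Finally, an element $g$ of a compact simple factor belongs to $K$ and commutes with $UA$. So $(x,\kappa)\mapsto(x,g\kappa)$ gives $gX_S\to X_S$. Hence $S'=S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take a Levi decomposition $G=R\rtimes S$, $\fg=\mathfrak r\rtimes\fs$. Let $\mathfrak z$ be the centralizer of $\fs$ in $\mathfrak r$, and let $\mathfrak c$ be a Cartan subalgebra of $\mathfrak z$. We have
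$$
\mathfrak r=\mathfrak z+[\fs,\mathfrak r]=\mathfrak c+[\mathfrak z,\mathfrak z]+[\fs,\mathfrak r]=\mathfrak c+\fn\;.
$$
The corresponding subgroup $C\subset R$ is nilpotent and simply connected, and it commutes with $S$. So multiplication is a surjective homomorphism
$$
G'=N\rtimes(S\times C)\to G\;.
$$
We are going to apply Proposition~\ref{p:extension} to $G'$. From now on, integrality refers to the representation $\fn$.

If an element of $S$ is integral for the adjoint representation, then it is integral for every representation, because each weight has a positive multiple in the root lattice. So Proposition~\ref{p:semisimple} remains true with the present meaning. If $S$ is trivial, let $X_S$ be a point.

By Lie's theorem, the eigenvalues of $R$ on $\fn$ are given by characters of $R/N$. Hence the integral elements of $C$ form a normal subgroup $C_0$, which is the inverse image of a subgroup of $R/N$. This subgroup spans $R/N$ because $G$ is admissible. So $C_0$ contains a full subgroup $\Sigma$ of $C$. The pair $X_\Sigma=(\Sigma\backslash\widehat\Sigma,p)$ is an integral marked $C$-foliation.

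Given $c\in C$, let $\Sigma'=\langle\Sigma,c\Sigma c^{-1}\rangle\subset C_0$. Let $\theta:\widehat\Sigma\to\widehat{\Sigma'}$ extend the conjugation by $c$, and let $\hat c\in\widehat{\Sigma'}$ project to $c$. The map $y\mapsto\theta(y)\hat c$ gives $cX_\Sigma\to X_{\Sigma'}$. Since also $X_\Sigma\to X_{\Sigma'}$, we get $cX_\Sigma\approx X_\Sigma$.

A product of commuting integral elements is integral. Therefore $X_S\times X_\Sigma$ satisfies the hypotheses of Proposition~\ref{p:extension} with $L=S\times C$. By that proposition and Corollary~\ref{c:sum}, every finite subset of $G'$ lies in the holonomy group of a marked $G'$-foliation. Composing the developing maps with $G'\to G$, the same holds for $G$. To make the leaves dense, add to the given generators the elements $\exp Y$ and $\exp(\sqrt2\,Y)$ for $Y$ in a basis of $\fg$.

It remains to check the last assertion. If $\fg$ is algebraic, then $\mathfrak r$ is the sum of $\fn$ and the Lie algebra of an algebraic torus. The latter is spanned by vectors $Y$ such that the eigenvalues of $\ad Y$ are all in $\Z$ or all in $i\Z$. Accordingly, $\exp(\log(3+2\sqrt2)\,Y)$ or $\exp(2\pi Y)$ is integral. So $G$ is admissible.
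\end{proof}

\begin{ex}\label{ex:SL3}
For any $u_1,\dots,u_d\in U$, the group $\langle\Delta_S,u_1,\dots,u_d\rangle$ is itself a holonomy group. Indeed, $\Delta$ is finitely generated \cite{BHC}, so we can take $\Gamma(X')=\Delta_S$ in Proposition~\ref{p:arith}. The group $\Sigma$ generated by $U_0$ and the $A_0$-conjugates of the elements $u_i$ is full by Lemma~\ref{l:full}. Now apply Proposition~\ref{p:sum}-(1) to $X_S\to X'$ and $X_S\to T[\Sigma]^S$.

For instance, take $O=\Z[\sqrt2]$, $\LL=\mathfrak{sl}_3(O)$ and $\Delta=\SL_3(O)$. Let $u_i$ be the elementary matrix with $(1,2)$-entry $t_i\in\R$. We obtain the inverse image of the elementary subgroup of $\SL_3(O[t_1,\dots,t_d])$. If the numbers $t_i$ are algebraically independent, this subgroup is the whole of $\SL_3(O[t_1,\dots,t_d])$ by Suslin's theorem \cite{Suslin}.
\end{ex}

\section{Deformations}\label{s:deform}

Transcendental holonomy produces deformations, by the following two standard facts.

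\begin{lem}\label{l:special}
Let $\RR\subset\R$ be a finitely generated ring, containing a transcendence basis $\tau=(\tau_1,\dots,\tau_m)$ of its field of fractions. There are a ball $B\subset\R^m$ around $\tau$ and a ring homomorphism $a\mapsto a(\cdot)$ from $\RR$ to the real analytic functions on $B$, such that $a(\tau)=a$ and $\tau_i(t)=t_i$. The function $a(\cdot)$ is constant if and only if $a$ is algebraic.
\end{lem}

\begin{proof}
Apply the implicit function theorem to the minimal polynomial of a primitive element over $\Q(\tau)$. This embeds the field of fractions in the ring of analytic germs at $\tau$, and the generators of $\RR$ are defined on a common ball. If $a$ is algebraic, then $a(\cdot)$ is constant by continuity. In general, $P(t,a(t))=0$ for some non-zero rational polynomial $P$. So $a(t)$ is algebraic for some rational point $t\in B$, which gives the converse.
\end{proof}

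\begin{lem}\label{l:ET}
Let $h_t:\pi_1M\to G$ be a smooth family of homomorphisms, where $h_\tau$ is the holonomy homomorphism of a marked $G$-foliation $(M,D)$. Then, for $t$ near $\tau$, it is the family of holonomy homomorphisms of a smooth family $(M,D_t)$ of marked $G$-foliations.
\end{lem}

\begin{proof}
The flat $G$-bundles defined by the maps $h_t$ form a bundle over $M\times B$, where $B$ is a ball around $\tau$. The section over $M\times\{\tau\}$ defined by $D$ extends to $M\times B$. This gives $h_t$-equivariant maps $D_t$, which are submersions for $t$ near $\tau$ because $M$ is compact.
\end{proof}

\begin{thm}\label{t:moduli}
Let $G$ be semisimple and non-trivial, and let $d\ge1$. There are a closed manifold $M$, elements $\sigma_1,\dots,\sigma_d\in\pi_1M$, and a smooth family of Lie $G$-foliations $\FF_t$ on $M$ with dense leaves, parametrized by a ball of $\R^d$, such that
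$$
\Tr\Ad(h_t(\sigma_i))=t_i\;,\qquad i=1,\dots,d\;.
$$
Each $\FF_t$ is diffeomorphic to at most countably many members of the family.
\end{thm}

\begin{proof}
The image of $\Tr\circ\Ad$ contains an interval. So Theorem~\ref{t:main} gives a marked foliation with dense leaves and elements $\sigma_i$ such that the numbers $\tau_i=\Tr\Ad(h(\sigma_i))$ are algebraically independent. Fix a basis of $\fg$ with algebraic structure constants. Let $\RR$ be generated by these constants and the matrix entries of $\Ad(h(\pi_1M))$, and complete the numbers $\tau_i$ to a transcendence basis.

Lemma~\ref{l:special} deforms $\Ad\circ h$ through homomorphisms to $\Aut(\fg)$. By continuity, they lift to a family $h_t:\pi_1M\to G$ with $h_\tau=h$. Keep the coordinates after the first $d$ fixed, and apply Lemma~\ref{l:ET}. The leaves remain dense for $t$ near $\tau$, because generating a dense subgroup is an open condition in a connected semisimple group \cite{BG}.

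When the leaves are dense, the foliation determines $\omega$ up to an automorphism of $\fg$ \cite{Molino}. So it determines the countable set $\Tr\Ad(h_t(\pi_1M))$, which contains every $t_i$. This proves the last assertion.
\end{proof}

\section{Distributional traces}\label{s:traces}

Let us recall from \cite{AK:Lie} that the maps $\phi_g$ induce a representation of $G$ on the reduced leafwise cohomology $\overline H{}^i(\FF)$. For $f\in C_c^\infty(G)$ supported near $e$, the operator $\int f(g)\,\phi_g^*\,dg$ on this space corresponds, by the leafwise Hodge isomorphism, to the restriction of a smoothing operator with values in the leafwise harmonic forms. Its trace is $\langle\Tr^i_\dis(\FF),f\rangle$. By Lidskii's theorem, this is the sum of its non-zero eigenvalues on $\overline H{}^i(\FF)$.

\begin{thm}\label{t:traces}
Let $G$ be semisimple and non-compact. There is a Lie $G$-foliation $\FF$ with dense leaves on a closed manifold such that $\Tr^1_\dis(\FF)-c\,\delta_e$ is not $C^\infty$ around $e$ for any constant $c$. In particular, \eqref{e:conj} need not be $C^\infty$ around $e$.
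\end{thm}

\begin{proof}
Let $S=G$ and $X_0=X_S$. By Proposition~\ref{p:semisimple} and Corollary~\ref{c:sum}, there is an arrow $X_0\to X_1$ with $\Gamma(X_1)$ dense. Construct $X$ as in the proof of Proposition~\ref{p:sum}-(2), with $g=e$ and $f_1=f_2$, and keep the notation of that proof. Let $\FF$ and $\FF_1$ be the foliations of $X$ and $X_1$. We show that one of them has the stated property.

Let $Q$ be the closure of $\Gamma(X_0)$. The functions on $M_0$ that are constant on the leaves form the $G$-module $C^\infty(Q\backslash G)$. We claim that
\begin{equation}\label{e:split}
\overline H{}^1(\FF)\cong\overline H{}^1(\FF_1)\oplus C^\infty(Q\backslash G)
\end{equation}
as topological $G$-modules.

Take a map $E\to E$ that is the identity outside the two tubes, moves points along their radii, and collapses the unit disks to their centers. Its composite with $\pi$ induces a map $r:M\to M_1$ with $r^*\omega_1=\omega$ and $r\circ j=\id$. On the neck~\eqref{e:neck}, let $\mu$ be a function of $\rho$ that equals $0$ near $0$ and $1$ near $1$. To a closed leafwise $1$-form $\alpha$ on $M_1$ and a function $\varphi\in C^\infty(Q\backslash G)$, assign the closed leafwise form
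\begin{equation}\label{e:Psi}
r^*\alpha+\varphi\,d\mu\;.
\end{equation}

Conversely, let $\eta$ be a closed leafwise $1$-form on $M$, and let $\alpha=j^*\eta$. The map $j$ induces isomorphisms between the fundamental groups of the leaves of $M_1$ and those of $E^\circ$. So the pull-back of $\eta-r^*\alpha$ to $E^\circ$ has a unique leafwise primitive $u$ with $u\circ j=0$. Locally, $u$ is obtained by integration along a smooth family of paths in the leaves. Hence it is smooth and depends continuously on $\eta$. It induces two functions $u_1$ and $u_2$ on the neck, one from each tube, and $\varphi=u_2-u_1$ is constant on the leaves. Thus $\varphi\in C^\infty(Q\backslash G)$. The function $w$ equal to $u_2-\mu\varphi$ on the neck and to $u$ elsewhere is smooth on $M$, and
$$
\eta=r^*\alpha+\varphi\,d\mu+d_\FF w\;.
$$
The map $\eta\mapsto(\alpha,\varphi)$ is a continuous left inverse of~\eqref{e:Psi}. If $\eta$ is exact, then $\alpha$ is exact and $\varphi=0$. So~\eqref{e:Psi} induces a topological isomorphism~\eqref{e:split}.

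To check equivariance, let $\phi_t$ and $\phi^1_t$ be the flows defined on $M$ and $M_1$ by some $Y\in\fg$. Then $\phi^1_{t-s}\circ r\circ\phi_s$ is an integrable homotopy between $\phi^1_t\circ r$ and $r\circ\phi_t$. Moreover $\phi_t$ can be chosen to preserve $\rho$ near the support of $d\mu$. This proves the claim.

By~\eqref{e:split}, $\Tr^1_\dis(\FF)-\Tr^1_\dis(\FF_1)$ is the character of $C^\infty(Q\backslash G)$ around $e$. Let $dq$ be a right Haar measure on $Q$. Since $Q\backslash G$ is compact, there is a non-negative $b\in C_c^\infty(G)$ with $\int_Qb(qy)\,dq=1$ for all $y$. Then
$$
\int_Gf(g)\,\varphi(xg)\,dg=\int_G\int_Qf(x^{-1}q^{-1}y)\,b(y)\,\varphi(y)\,dq\,dy\;.
$$
So the character is the positive measure
$$
f\mapsto\int_G\int_Qf(y^{-1}q^{-1}y)\,b(y)\,dq\,dy\;.
$$
It is concentrated on the conjugates of $Q\subset UA_0Z$. Their union is a null set, because the non-constant analytic function $\Tr\circ\Ad$ takes countably many values on it. On the other hand, $Q$ is not discrete, because $U_0$ is non-trivial and some element of $A_0$ contracts $U$. So $e$ is an accumulation point of the support of this measure. Therefore, around $e$, the measure is not the sum of a multiple of $\delta_e$ and a $C^\infty$ function.
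\end{proof}

\section{Groups without Lie foliations}\label{s:obstruction}

\begin{thm}\label{t:obstruction}
Let $\lambda_1,\dots,\lambda_n$ be non-zero real numbers.
\begin{enumerate}
\item If some closed manifold carries a Lie $G_\lambda$-foliation, then there is a real $\ell\ne0$ such that all the numbers $e^{\lambda_k\ell}$ are algebraic.
\item Suppose that the $\Q$-linear span of $\lambda_1,\dots,\lambda_n$ does not have dimension two. Then some closed manifold carries a Lie $G_\lambda$-foliation if and only if $G_\lambda$ is admissible.
\end{enumerate}
\end{thm}

Let $\GA$ be the group of maps $g(x)=ax+b$ of $\R$ with $a>0$, and call $a=a(g)$ the {\em multiplier} of $g$. For a closed connected manifold $M$, let $\Pi$ be $H_1(M;\Z)$ modulo torsion, and let $\T=\operatorname{Hom}(\Pi,\C^*)$. The set
$$
J=\{\psi\in\T\mid H^*(M;\C_\psi)\ne0\}
$$
is Zariski closed, and it contains the trivial character.

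\begin{lem}\label{l:companion}
Let $(M,D)$ be a marked $\GA$-foliation, and let $\chi=a\circ h\in\T$. For any $\psi\in\T$, the following holds:
\begin{enumerate}
\item The set of $s\in\C$ with $\psi\chi^s\in J$ is discrete.
\item If $\psi\in J$, then $\psi\chi^j\in J$ for some integer $j\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove vanishing results by means of chain maps homotopic to the identity, as in \cite{BR}. Triangulate $M$. Lifts $e_1,\dots,e_m$ of the simplices form a basis of the chain complex of $\widetilde M$ over $\Z[\pi_1M]$. For a complex $\GA$-module $V$, let $H(V)=H^*(M;V\otimes\C_\psi)$. Its space of cochains is $V^m$.

Let $\Omega\subset\GA$ be the image by $D$ of the union of the closed simplices that meet some $e_i$. For $g\in\GA$, a simplicial approximation of $\phi_g$ gives an equivariant chain map homotopic to the identity. By~\eqref{e:phi g}, its matrix only involves elements $\sigma\in\pi_1M$ with
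\begin{equation}\label{e:control}
h(\sigma)\in\Omega g\Omega^{-1}\;.
\end{equation}
Let $P_g$ be the induced operator on $V^m$. Its entries are integral combinations of the corresponding operators $\psi(\sigma)h(\sigma)$. If $u$ is a cocycle and $v=\sum_{l\ge0}P_g^lu$ converges, then $v$ is a cocycle, and $u=(1-P_g)v$ is a coboundary.

For a space $V$ of functions or distributions on $\R$, let $V_s$ denote it with the action
$$
(g\cdot u)(x)=a(g)^{-s}u(g^{-1}x)\;.
$$
We use the spaces $\C$, $C^\infty$, $\DD'$ and $\EE'$, and the spaces $\DD'_+$ and $\DD'_-$ of distributions whose support is bounded from below and from above, respectively. There are three useful choices of $g$.

First, choose $g$ so that all multipliers in $\Omega g\Omega^{-1}$ are at least $2$. The inverses of these maps send each large interval $I=[-\rho,\rho]$ into itself. So $P_g$ has norm at most $C\,2^{-\Re s}$ on $C^k(I)_s^m$ when $\Re s\ge0$, with $C$ independent of $k$ and $\rho$. Hence
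\begin{equation}\label{e:smooth}
H(\C_s)=0\;,\quad H(C^\infty_s)=0\qquad\text{for $\Re s\gg0$}\;.
\end{equation}
This proves~(1), because that set is analytic in $\C$.

Second, choose $g$ so that those multipliers are at most $1/2$. The same estimate applies to the transpose of $P_g$, giving $H(\EE'_s)=0$ for $\Re s\ll0$.

Third, consider a cocycle of $(\DD'_+)_s$ supported in $[-\rho,\infty)$. Take $g(x)=ax+b$, first with $a$ large and then with $b$ large. Every $g'\in\Omega g\Omega^{-1}$ then satisfies $g'(x)\ge x+1$ for $x\ge-\rho$, and the series defining $v$ is locally finite. So $H((\DD'_+)_s)=0$ for all $s$, and likewise for $\DD'_-$. From the exact sequence $0\to\EE'\to\DD'_+\oplus\DD'_-\to\DD'\to0$, we get
\begin{equation}\label{e:distr}
H(\DD'_s)=0\qquad\text{for $\Re s\ll0$}\;.
\end{equation}

For $V=C^\infty$ and $V=\DD'$, differentiation gives exact sequences
$$
0\to\C_s\to V_s\to V_{s+1}\to0\;.
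$$
Call $s$ {\em good} if $H(\C_{s+j})=0$ for all integers $j\ne0$. If $s$ is good, then these sequences, together with~\eqref{e:smooth} and~\eqref{e:distr}, give $H(C^\infty_{s+1})=0$ and $H(\DD'_s)=0$. Thus
\begin{equation}\label{e:micro}
H^{i+1}(\C_s)\cong H^{i+1}(C^\infty_s)\cong H^i((\DD'/C^\infty)_s)\qquad\text{for all $i\in\Z$}\;.
\end{equation}

Up to isomorphism, the module $(\DD'/C^\infty)_s$ is independent of $s$. To see this, consider the Riesz distributions $r_z=x_+^{z-1}/\Gamma(z)$, $z\in\C$. They are homogeneous of degree $z-1$, supported in $[0,\infty)$ and smooth away from $0$, and they satisfy $r_z*r_{-z}=\delta$. Let $\vartheta\in C_c^\infty(\R)$ equal $1$ near $0$. Convolution with $\vartheta r_z$ defines an operator $I_z$ on $\DD'/C^\infty$ that is independent of $\vartheta$ and has inverse $I_{-z}$. By homogeneity, $I_{-s}$ intertwines the actions with parameters $0$ and $s$.

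If~(2) were false, then $0$ would be good, with $H(\C_0)\ne0$. By~(1), there is also a good $s$ with $H(\C_s)=0$. This contradicts~\eqref{e:micro}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:obstruction}]
Consider a marked $G_\lambda$-foliation on $M$, and let $\alpha:\Pi\to\R$ be the component of its holonomy homomorphism in $G_\lambda/\R^n$. The $n$ coordinate projections $G_\lambda\to\GA$ give marked $\GA$-foliations on $M$, with multiplier characters $\chi_k=e^{\lambda_k\alpha}$. Let $\Pi_0\subset\Pi$ be the subgroup where all the characters $\chi_k$ take algebraic values. It is a direct summand, and its annihilator is a subtorus $\T_0\subset\T$.

Apply Lemma~\ref{l:special} to the ring generated by the coefficients of the elements of these $n$ holonomy groups, and then apply Lemma~\ref{l:ET}. We get families of marked $\GA$-foliations on $M$, whose multiplier characters $\chi_{k,t}$, $t\in B$, belong to $\chi_k\T_0$.

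For $b\in\Z^n$, write $\chi^b=\prod_k\chi_k^{b_k}$. Consider the non-empty countable family formed by the irreducible components of all the sets $J\cap\chi^b\T_0$. Let $Y$ be a member of maximal dimension, and fix $k$. By Lemma~\ref{l:companion}-(2), for each $t$, the variety $Y$ is covered by the sets $\chi_{k,t}^{-j}Y'$, where $j\ne0$ and $Y'$ is in the family. An irreducible complex variety is not a countable union of proper subvarieties. So, by the maximality of $\dim Y$,
\begin{equation}\label{e:Y}
\chi_{k,t}^{j}\,Y=Y'
\end{equation}
for some $j\ne0$ and $Y'$. For fixed $j$ and $Y'$, this is a closed condition on $t$. By Baire's theorem, it holds on a smaller ball with the same $j=j_k$ and the same $Y'$.

Let $\T_Y\subset\T$ be the algebraic subgroup that stabilizes $Y$. By~\eqref{e:Y}, it contains $(\chi_{k,t}/\chi_{k,t'})^{j_k}$ for all $t$ and $t'$ in that ball. So, if $\sigma\in\Pi$ is annihilated by $\T_Y$, then the analytic function $t\mapsto\chi_{k,t}(\sigma)$ is constant. This holds for every $k$, and thus $\sigma\in\Pi_0$ by Lemma~\ref{l:special}. Hence $\T_0\subset\T_Y$, and $Y$ is a whole coset $\chi^{b_0}\T_0$. By~\eqref{e:Y}, we have proved that
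\begin{equation}\label{e:cosets}
\chi^{b_0}\T_0\subset J\;,\qquad\chi^{b_0}\chi_k^{j_k}\T_0\subset J\quad(k=1,\dots,n)\;.
\end{equation}
If $\alpha$ vanished on $\Pi_0$, then $\T_0$ would contain $\chi_1^s$ for all $s\in\C$, contradicting Lemma~\ref{l:companion}-(1). This proves~(1).

In~(2), admissibility means that the numbers $e^{\lambda_k\ell}$ are algebraic units for some $\ell\ne0$. It is sufficient by Theorem~\ref{t:main}, and it always holds if the span of the weights has dimension one. So assume that this dimension is at least three, and keep the above notation. The six exponentials theorem \cite[Chapter~II]{Lang} states that, if $x_1,x_2$ are linearly independent over $\Q$, and so are $y_1,y_2,y_3$, then some $e^{x_iy_j}$ is transcendental. Hence $\alpha(\Pi_0)=\ell\,\Z$ for some $\ell\ne0$.

We claim that, if $\chi^b\T_0\subset J$, then the algebraic number $\xi=\exp(\ell\sum_kb_k\lambda_k)$ is a unit. Otherwise, there is a non-archimedean valuation $v$ of $\Q(\xi)$ with $c=v(\xi)/\ell\ne0$. Choose $\psi\in\chi^b\T_0$ with algebraically independent values on a basis of a complement of $\Pi_0$. Then $v$ extends to the field generated by the values of $\psi$ so that $v\circ\psi=c\,\alpha$.

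Consider the first $\GA$-foliation. Take $g$ with a very large or very small multiplier, so that $c\,\alpha(\sigma)>0$ whenever~\eqref{e:control} holds. The entries of $P_g$ on the cochains with coefficients in $\C_\psi$ then have positive valuation. So $1-P_g$ is invertible, and $\psi\notin J$, which is a contradiction.

By this claim and~\eqref{e:cosets}, each $e^{j_k\lambda_k\ell}$ is a unit. Hence so is each $e^{\lambda_k\ell}$.
\end{proof}

\begin{cor}
The Lie algebra with basis $T,X,Y$ and brackets
$$
[T,X]=X\;,\qquad[T,Y]=\sqrt2\,Y\;,\qquad[X,Y]=0
$$
is not the structural Lie algebra of any Lie foliation or Riemannian foliation on a closed manifold.
\end{cor}

\begin{proof}
By the Gelfond--Schneider theorem \cite{Lang}, $e^\ell$ and $e^{\sqrt2\,\ell}$ cannot both be algebraic if $\ell\ne0$. So the case of Lie foliations follows from Theorem~\ref{t:obstruction}-(1). The structural Lie algebra of a Riemannian foliation is that of a Lie foliation on a leaf closure in its bundle of transverse orthonormal frames \cite{Molino}.
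\end{proof}

\end{document}
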